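# Global existence for the two-dimensional Euler–Poisson system for ions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Euler–Poisson system for ions with Boltzmann electrons in the plane. We prove that small, smooth, integrable and irrotational perturbations of the constant equilibrium give global smooth solutions, which scatter. This is the two-dimensional counterpart of a theorem of Guo and Pausader in dimension three. It holds for every ion temperature, including zero, and the perturbation need not have zero mean.

The proof combines an energy method with dispersive estimates. Long waves are the main obstacle. They are controlled by a refined Strichartz estimate in which the time axis is cut at a point depending on the frequency, following an idea of Pilod, Selberg, Taki and Tesfahun.

## 1. Introduction

### 1.1. General setting

When the electrons of a plasma are in thermal equilibrium, the motion of the ions is described by

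$$
\begin{cases}
\partial_t n+\operatorname{div}((1+n)v)=0,\\
\partial_t v+v\cdot\nabla v+\tau\nabla\ln(1+n)+\nabla\phi=0,\\
\Delta\phi=e^{\phi}-1-n .
\end{cases}\tag{1.1}
$$

The unknowns are the ion density $1+n$, the velocity $v$ and the electric potential $\phi$. The constant $\tau\ge0$ is the ratio of the ion temperature to the electron temperature. We take $x\in\mathbb R^2$ and assume $\operatorname{curl}v=0$, a condition preserved by the flow.

Without the electric field and with $\tau>0$, (1.1) is the compressible Euler system, where small smooth data can produce singularities [20]. The field makes the waves dispersive, with dispersion relation

$$
\Lambda(\xi)=|\xi|\,q(\xi),\qquad q(\xi)=\Big(\tau+\frac1{1+|\xi|^2}\Big)^{1/2}.\tag{1.2}
$$

The question is whether this dispersion prevents singularities for all time. It is weak in two places.

First, $\Lambda(\xi)=q(0)|\xi|-|\xi|^3/(2q(0))+\dots$ near the origin, as for shallow water waves. Three long waves travelling in nearly the same direction are therefore almost resonant.

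Second, for $\tau>0$ the radial function $\Lambda$ has an inflection point. Linear waves in the plane then decay only like $t^{-5/6}$.

### 1.2. Former well-posedness results

For the Euler–Poisson system for *electrons*, whose dispersion is of Klein–Gordon type, small irrotational global solutions are known in dimensions three, two and one. These results are due to Guo [6], to Ionescu and Pausader [13] and Li and Wu [17], and to Guo, Han and Zhang [7], respectively.

For the *ion* system (1.1), the local theory is classical [15, 16]. Guo and Pausader [9] proved global existence in dimension three for $\tau>0$. Guo, Ionescu and Pausader [8] then treated the full two-fluid model in the same dimension. In dimension one there are arbitrarily small solitary waves [2], while Bae and Kawagoe [1] proved nonexistence results for localized solitary waves in higher dimensions. In the plane, a long but finite lifespan was obtained by Cui [3]. To my knowledge, global existence in the plane has remained open, for warm and for cold ions.

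Each of the two difficulties appears separately in the theory of water waves. Wang [24] handled the long wave degeneracy for gravity waves over a flat bottom. Deng, Ionescu, Pausader and Pusateri [4] handled the decay rate $t^{-5/6}$ for gravity-capillary waves. Gravity waves in deep water have neither degeneracy, and for them localization of the data has been weakened by Zheng [25] and removed by Ifrim, Pineau and Tataru [12].

Pilod, Selberg, Taki and Tesfahun [18] combined energy estimates with refined Strichartz estimates to lengthen the lifespan of Whitham-type models in shallow water. Related models are treated in [14, 23]. The lifespans in these papers are finite powers of the small parameters.

### 1.3. Main results

**Definition 1.1.** The space $\mathcal H^N$ consists of the pairs $(n,v)$ with $\operatorname{curl}v=0$ and

$$
\|(n,v)\|_{\mathcal H^N}:=\|q(D)n\|_{H^N}+\|v\|_{H^N}<\infty .
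$$

Thus $n\in H^N$ if $\tau>0$, and $n\in H^{N-1}$ if $\tau=0$.

The linear part of (1.1) is diagonalized by

$$
u=q(D)n-i|D|^{-1}\operatorname{div}v.\tag{1.3}
$$

Let $\beta=5/6$ if $\tau>0$, and $\beta=1$ if $\tau=0$.

**Theorem 1.2.** *Let $\tau\ge0$, $0<\delta\le 1/100$, and let $N\ge600\delta^{-2}$ be an integer. There is $\epsilon_0>0$ such that the following holds. If $\operatorname{curl}v_0=0$ and*

$$
\|(n_0,v_0)\|_{\mathcal H^N}+\|(n_0,v_0)\|_{L^1(\mathbb R^2)}\le\epsilon\le\epsilon_0,\tag{1.4}
$$

*then (1.1) has a unique global solution $(n,v)\in C(\mathbb R;\mathcal H^N)\cap C^1(\mathbb R;\mathcal H^{N-1})$ with these data. For all $t\in\mathbb R$,*

$$
\|(n,v)(t)\|_{\mathcal H^N}\lesssim\epsilon,\qquad
\|(n,v,\phi)(t)\|_{L^\infty}\lesssim\epsilon\langle t\rangle^{-\beta+3\delta}.\tag{1.5}
$$

*Moreover, there are $u_\pm\in H^N$ such that $e^{it\Lambda(D)}u(t)\to u_\pm$ in $H^s$ as $t\to\pm\infty$, for every $s<N$.*

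**Remark 1.3.** The decay in (1.5) is the linear rate up to the arbitrarily small loss $3\delta$. No such decay holds in dimension one, because of the small solitary waves. The value of $N$ has not been optimized.

**Remark 1.4.** There are no weights or vector fields in (1.4), and $\int n_0\,dx$ may be nonzero. In that case $|D|^{-1}u(0)\notin L^2$.

**Remark 1.5.** Restore the Debye length $\ell\le1$ by writing the last equation as $\ell^2\Delta\phi=e^\phi-1-n$. After rescaling $(t,x)$ by $\ell$, Theorem 1.2 gives global existence for data of size at most $\epsilon_0\ell^2$. This is the long wave regime, with $\ell^2$ in the role of the shallowness parameter of [18].

### 1.4. Strategy and outline

A modified energy gives an inequality of the form

$$
\frac{d}{dt}E_N\lesssim\|(n,v)\|_{W^{20,p}}^2\,E_N,\qquad p=\frac4{1-\delta}.
$$

It is therefore enough to prove decay slightly faster than $t^{-1/2}$ in $L^p$.

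We remove the quadratic terms by a normal form [19] and use Duhamel's formula in Lebesgue spaces, as in [22]. As observed in [9], the new cubic terms have the schematic form

$$
u\cdot u\cdot|D|^{-1}u .\tag{1.6}
$$

They also carry a singular multiplier, of a kind that occurs for the Gross–Pitaevskii equation [10]. We show that it causes no further low frequency loss when the three Hölder exponents are at least $2$. The proof is a decomposition into angular sectors. This range of exponents is familiar from the bilinear disc multiplier [5].

We estimate (1.6) in $L^{2/(2-\delta)}$. Because of the inflection point, the first two factors supply only $t^{-1-\delta/3}$. For the last factor we need a bound

$$
\|P_\lambda u(t)\|_{L^2}\lesssim\epsilon\lambda^{1-\gamma},\qquad\lambda\le1,\tag{1.7}
$$

and the argument closes when $\gamma<\delta/2$. Duhamel's formula and Bernstein's inequality give only $\gamma=\delta$.

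Here we use the idea of [18]. In that paper, Bernstein's inequality is used on one side of a threshold linking time and frequency, Strichartz estimates are used on the other side, and the threshold is a free parameter chosen to balance the two. We cut the time axis at a time $T_\lambda$. Before $T_\lambda$ we apply Bernstein's inequality to the original equation. After $T_\lambda$ we apply a long wave Strichartz estimate to the cubic equation. Up to a negligible loss, the two contributions to $\lambda^{-1}\|P_\lambda u\|_{L^2}$ are

$$
(\lambda T_\lambda)^{2\delta}\qquad\text{and}\qquad\lambda^{-\delta}(\lambda T_\lambda)^{-(1-\delta)/4}.
$$

The choice $T_\lambda=\lambda^{-1-5\delta}$ gives (1.7) with $\gamma=11\delta^2$. This loss is quadratic in $\delta$, and so the argument closes.

Section 2 contains the splitting estimate for a general equation. Section 3 proves the linear decay estimates and the refined Strichartz estimate. Section 4 treats the singular multiplier. Theorem 1.2 is proved in Section 5.

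### 1.5. Notation

- Implicit constants may depend on $\tau,\delta,N$, but not on time, frequencies or $\epsilon$.
- We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $L=(1-\Delta)^{-1}$. The letters $q,\Lambda,L$ denote operators, their symbols, and the corresponding functions of $|\xi|$.
- The letters $\lambda,\mu,\nu$ denote elements of $2^{\mathbb Z}$.
- Fix an even $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. Put $\varphi(r)=\chi(r)-\chi(2r)$ and $f_\lambda=P_\lambda f=\varphi(|D|/\lambda)f$.
- Fix $\tilde\varphi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$, and put $\tilde P_\lambda=\tilde\varphi(|D|/\lambda)$.
- We write $f^+=f$ and $f^-=\bar f$.
- For $a\in[-1,1]$, $[a]$ denotes $L^p(\mathbb R^2)$ with $1/p=(1-a)/2$, and $\|\cdot\|_{k,[a]}$ is the norm of $W^{k,p}$. Thus $[-1]=L^1$, $[0]=L^2$, $[1]=L^\infty$, and $[a]$, $[-a]$ have conjugate exponents. The inequalities of Hölder and Bernstein read
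$$
\|fg\|_{[a+a'-1]}\le\|f\|_{[a]}\|g\|_{[a']},\qquad \|f_\lambda\|_{[a]}\lesssim\lambda^{a-a'}\|f_\lambda\|_{[a']}\quad(a'\le a).
$$
- We fix $b=1-\delta$, $\gamma=11\delta^2$ and $\kappa=\delta^2/10$. Note that $\gamma\le0.11\,\delta$.
- The set $\mathcal A$ of five indices $a$, and the decay rates $d(a)$, are defined by the following table.

| $a$ | $0$ | $\frac12-\delta$ | $\frac12$ | $\frac12+\frac\delta2$ | $1-2\delta$ |
|---|---|---|---|---|---|
| $d(a)$ | $0$ | $\frac12-\delta$ | $\frac12-\frac\delta6$ | $\frac12+\frac\delta6$ | $\beta-2\delta$ |

## 2. A splitting estimate for an inhomogeneous equation

Let $M$ be a real symbol. Suppose that, for some $s\in[2,\infty]$ and some frequency $\lambda$,

$$
\|e^{-itM(D)}\tilde P_\lambda f\|_{L^s(\mathbb R;[b])}\le A(\lambda)\|f\|_{L^2}.\tag{2.1}
$$

The next statement plays the role of [18, Theorem 2.1]. It involves two unknowns, since we change unknown at the splitting time.

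**Proposition 2.1.** *Assume (2.1), and let*

$$
(\partial_t+iM(D))u_\lambda=f_\lambda,\qquad(\partial_t+iM(D))w_\lambda=h_\lambda
$$

*on $[0,T]$. Extend $f_\lambda$ and $h_\lambda$ by zero for $t>T$. Then, for every $a\in[0,1]$ and every $T_\lambda>0$,*

$$
\begin{aligned}
\sup_{[0,T]}\|u_\lambda\|_{L^2}\lesssim{}&\|u_\lambda(0)\|_{L^2}+\sup_{[0,T]}\|u_\lambda-w_\lambda\|_{L^2}\\
&+\lambda^a\|f_\lambda\|_{L^1((0,T_\lambda);[-a])}+A(\lambda)\|h_\lambda\|_{L^{s'}((T_\lambda,\infty);[-b])}.
\end{aligned}
$$

*Proof.* For $t\le T_\lambda$, use Duhamel's formula for $u_\lambda$ and the bound $\|f_\lambda\|_{L^2}\lesssim\lambda^a\|f_\lambda\|_{[-a]}$. For $t>T_\lambda$, use Duhamel's formula for $w_\lambda$ from time $T_\lambda$. The dual of (2.1) gives

$$
\|w_\lambda(t)\|_{L^2}\le\|w_\lambda(T_\lambda)\|_{L^2}+A(\lambda)\|h_\lambda\|_{L^{s'}((T_\lambda,t);[-b])}.
$$

It remains to replace $w_\lambda$ by $u_\lambda$ at the two times $T_\lambda$ and $t$. ∎

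## 3. Dispersive estimates for linear ion-acoustic waves

Put $S(t)=e^{-it\Lambda}$. With $s=\langle r\rangle^{-2}$, differentiation of (1.2) gives

$$
\Lambda'(r)=\frac{\tau+s^2}{q},\qquad\Lambda''(r)=-\frac{rs^2(3s^2+4\tau s-\tau)}{q^3}.
$$

Hence $\Lambda$ is increasing, $\Lambda'(r)\gtrsim\langle r\rangle^{-3}$, and $\Lambda'$ varies by a bounded factor on dyadic intervals. If $\tau=0$, then $|\Lambda''(r)|=3r\langle r\rangle^{-5}$. If $\tau>0$, then $\Lambda''$ has exactly one positive zero $r_0$, which is simple, and

$$
|\Lambda''(r)|\gtrsim r\langle r\rangle^{-5}\min(1,|r-r_0|).\tag{3.1}
$$

We will also use that $q$ is decreasing and that

$$
\langle\xi\rangle^{-1}\lesssim q(\xi)\lesssim1,\qquad|\partial^\alpha q(\xi)|\lesssim q(\xi)|\xi|^{-|\alpha|}.\tag{3.2}
$$

### 3.1. Dispersive decay

**Lemma 3.1 (Frequency-localized decay).** *For $a\in\mathcal A$ and all $\lambda$,*

$$
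\|S(t)f_\lambda\|_{[a]}\lesssim\lambda^{b-a}\langle\lambda\rangle^4\langle t\rangle^{-d(a)}\|f_\lambda\|_{[-b]}.\tag{3.3}
$$

*For $\lambda\le1$ we also have*

$$
\|S(t)\tilde P_\lambda f\|_{L^\infty}\lesssim\lambda^{3/2}|t|^{-1/2}\|f\|_{L^1}.\tag{3.4}
$$

*Proof.* We may take $t>0$. Let $\psi$ be supported in an interval $I\subset[\lambda/4,4\lambda]$, with $\|\psi\|_{L^\infty}+\|\psi'\|_{L^1}\lesssim1$. The kernel of $S(t)\psi(|D|)$ is

$$
K(x)=\frac1{2\pi}\int e^{-it\Lambda(r)}J_0(r|x|)\psi(r)\,r\,dr .
$$

We claim that

$$
\|K\|_{L^\infty}\lesssim\frac{\lambda}{t\Lambda'(\lambda)}+\Big(\frac{\lambda}{t\Lambda'(\lambda)}\Big)^{1/2}\min\Big\{|I|,\ \big(t\inf_I|\Lambda''|\big)^{-1/2}\Big\}.\tag{3.5}
$$

If $|x|\le\frac t2\inf_I\Lambda'$, write $J_0(r|x|)$ as the average of $e^{ir|x|\cos\omega}$ over $\omega$. The derivative of the phase in $r$ has size $t\Lambda'(\lambda)$, and $I$ splits into at most two intervals on which it is monotone. One integration by parts gives the first term.

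Otherwise, write $J_0(z)=\sum_\pm e^{\pm iz}j_\pm(z)$ with $|j_\pm(z)|+z|j_\pm'(z)|\lesssim z^{-1/2}$. The amplitude $j_\pm(r|x|)\psi(r)r$ has supremum and total variation $O((\lambda/|x|)^{1/2})$. The trivial bound and van der Corput's second derivative test [21, Chapter VIII] give the second term. This proves (3.5).

Estimate (3.4) follows from (3.5) when $\lambda t\ge1$, and from $|K|\lesssim\lambda^2$ when $\lambda t\le1$.

For $t\le1$, (3.3) follows from Bernstein's inequality, so let $t\ge1$. We interpolate between $L^1\to L^\infty$, $L^1\to L^2$ and $L^2\to L^2$, with weights $a$, $b-a$ and $1-b$. This gives

$$
\|S(t)\psi(|D|)\|_{[-b]\to[a]}\lesssim\|K\|_{L^\infty}^{a}\|K\|_{L^2}^{b-a}.\tag{3.6}
$$

If $\tau=0$ or $r_0\notin[\lambda/8,8\lambda]$, take $\psi=\tilde\varphi(\cdot/\lambda)$. Then $\|K\|_{L^\infty}\lesssim\langle\lambda\rangle^4t^{-1}$ and $\|K\|_{L^2}\lesssim\lambda$. This proves (3.3), since $d(a)\le a$.

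In the remaining case $\lambda\sim1$. Split $\tilde\varphi(\cdot/\lambda)$ smoothly into a piece with $|r-r_0|\lesssim h=t^{-1/3}$ and pieces with $|r-r_0|\sim h$, for dyadic $t^{-1/3}\lesssim h\lesssim1$. By (3.1) and (3.5), every piece satisfies

$$
\|K\|_{L^\infty}\lesssim t^{-1}h^{-1/2},\qquad\|K\|_{L^2}\lesssim h^{1/2}.
$$

So (3.6) is $O(t^{-a}h^{b/2-a})$. The sum over $h$ is $O(t^{-a})$ if $a<b/2$, and $O(t^{-2a/3-b/6})$ if $a>b/2$.

The first two elements of $\mathcal A$ are smaller than $b/2$. For the other three, $2a/3+b/6$ equals $\frac12-\frac\delta6$, $\frac12+\frac\delta6$ and $\frac56-\frac{3\delta}2$. In each case the rate is at least $d(a)$. ∎

### 3.2. Refined Strichartz estimates

**Lemma 3.2 (Long wave Strichartz estimate).** *For $\lambda\le1$,*

$$
\|S(t)\tilde P_\lambda f\|_{L^{4/b}(\mathbb R;[b])}\lesssim\lambda^{3b/4}\|f\|_{L^2}.
$$

*Proof.* Interpolating (3.4) with the $L^2$ bound gives $\|S(t)\tilde P_\lambda^2\|_{[-b]\to[b]}\lesssim\lambda^{3b/2}|t|^{-b/2}$. The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality finish the proof. ∎

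**Corollary 3.3 (Refined Strichartz estimate).** *Let $\lambda\le1$ and*

$$
(\partial_t+i\Lambda)u_\lambda=|D|F_\lambda,\qquad(\partial_t+i\Lambda)w_\lambda=\mathcal C_\lambda
$$

*on $[0,T]$. Suppose that, on this interval,*

$$
\|u_\lambda(0)\|_{L^2}+\|u_\lambda-w_\lambda\|_{L^2}\le K\lambda,\qquad
\|F_\lambda\|_{[-2\delta]}\le K\langle t\rangle^{-1+2\delta+2\kappa},\qquad
\|\mathcal C_\lambda\|_{[-b]}\le K\langle t\rangle^{-1}.
$$

*Then $\|u_\lambda(t)\|_{L^2}\lesssim K\lambda^{1-\gamma}$ on $[0,T]$.*

*Proof.* Apply Proposition 2.1 with $a=2\delta$, $s=4/b$ and $T_\lambda\ge1$. We obtain

$$
\|u_\lambda(t)\|_{L^2}\lesssim K\big(\lambda+\lambda^{1+2\delta}T_\lambda^{2\delta+2\kappa}+\lambda^{3b/4}T_\lambda^{-b/4}\big).
$$

Choose $T_\lambda=\lambda^{-1-5\delta}$. The power of $\lambda$ in the second term is $1-10\delta^2-2\kappa(1+5\delta)\ge1-\gamma$. In the third term it is $(1-\delta)(1+5\delta/4)\ge1$. ∎

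## 4. Resonance and multiplier estimates

For $\xi_1+\xi_2+\xi_3=0$ and $\sigma\in\{\pm\}^3$, define

$$
\Phi_\sigma=\sum_{j=1}^3\sigma_j\Lambda(\xi_j),\qquad
\mathcal T_m(f_1,f_2,f_3)=\frac1{(2\pi)^4}\iint m\,\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\,d\xi_1d\xi_2 .
$$

We work on a dyadic region $\lambda_j/4\le|\xi_j|\le4\lambda_j$, and put $\mu=\min_j\lambda_j$ and $\lambda=\max_j\lambda_j$. After relabelling, $\lambda_1=\mu$. If the region is nonempty, then $\lambda_2\sim\lambda_3\sim\lambda$. We write $\mu\ll\lambda$ for $\mu\le2^{-6}\lambda$.

**Definition 4.1 (Symbol class).** We write $m\in\mathcal S(M)$ if, on this region and in the coordinates $(\xi_1,\xi_2)$,

$$
|\partial_{\xi_1}^{\alpha}\partial_{\xi_2}^{\alpha'}m|\lesssim M\mu^{-|\alpha|}\lambda^{-|\alpha'|},\qquad|\alpha|+|\alpha'|\le6 .
$$

For such a symbol, put $\tilde m=m\prod_j\tilde\varphi(|\xi_j|/\lambda_j)$. Integration by parts bounds its inverse Fourier transform $K$ by a multiple of $M\mu^2\lambda^2(1+\mu|y_1|+\lambda|y_2|)^{-6}$. Therefore

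$$
\begin{gathered}
\mathcal T_{\tilde m}(f_1,f_2,f_3)=\iiint K(y_1,y_2)f_1(x-y_1)f_2(x-y_2)f_3(x)\,dx\,dy_1dy_2,\\
\iint|K|\,(1+\lambda|y_2|)\,dy_1dy_2\lesssim M .
\end{gathered}\tag{4.1}
$$

We record a cancellation rule. Let $\mu\ll\lambda$, and let $k(\xi_2,\xi_3)$ satisfy $|\partial^\alpha k|\lesssim M\lambda^{-|\alpha|}$ for all $\alpha$ when $|\xi_2|\sim|\xi_3|\sim\lambda$. Then

$$
k(\xi,-\xi)\equiv0\quad\Longrightarrow\quad k\in\mathcal S(M\mu/\lambda),\tag{4.2}
$$

because $k(\xi_2,\xi_3)=-\int_0^1\xi_1\cdot(\nabla_{\xi_3}k)(\xi_2,-\xi_2-s\xi_1)\,ds$.

### 4.1. The resonance function

**Lemma 4.2.** *For every $\sigma$,*

$$
|\Phi_\sigma|\gtrsim\frac{\mu\lambda^2}{\langle\mu\rangle^2\langle\lambda\rangle^2}.\tag{4.3}
$$

*If $\lambda\le1$, then*

$$
|\Phi_\sigma|\gtrsim\mu\Big(\lambda^2+\frac{|\xi_1\wedge\xi_2|^2}{\mu^2\lambda^2}\Big).\tag{4.4}
$$

*Proof.* Let $r_1\le r_2\le r_3$ be the three lengths, and let $R=r_1+r_2\ge r_3$. Since $\Lambda$ increases and $q$ decreases,

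$$
|\Phi_\sigma|\ge\Lambda(r_1)+\Lambda(r_2)-\Lambda(r_3)\ge r_1\big(q(r_1)-q(R)\big)+\big(\Lambda(R)-\Lambda(r_3)\big).
$$

Both terms on the right are nonnegative. The first gives (4.3), because

$$
q(r_1)-q(R)\ge\frac{R^2-r_1^2}{2q(0)\langle r_1\rangle^2\langle R\rangle^2}.
$$

Now let $\lambda\le1$, and let $\omega$ be the angle between the two shortest vectors. Then

$$
\Lambda(R)-\Lambda(r_3)\gtrsim R-r_3=\frac{2r_1r_2(1-\cos\omega)}{R+r_3}\gtrsim r_1\sin^2\omega .
$$

Since $|\xi_i\wedge\xi_j|$ is the same for all pairs $i\ne j$, this gives (4.4). ∎

We call a dyadic region, together with a choice of signs, *elliptic* if $\mu\ll\lambda$ and $\sigma_2=\sigma_3$.

**Lemma 4.3.** *In the elliptic case, $\Phi_\sigma^{-1}\in\mathcal S(\langle\lambda\rangle/\lambda)$. In the other cases $\Phi_\sigma\in\mathcal S(\mu)$, and if also $\lambda\ge1$, then $\Phi_\sigma^{-1}\in\mathcal S(\mu^{-1}\langle\mu\rangle^{14})$.*

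*Proof.* In the elliptic case, $|\Phi_\sigma|\ge\Lambda(\xi_2)\sim\Lambda(\lambda)\gtrsim\lambda/\langle\lambda\rangle$, and $\Phi_\sigma\in\mathcal S(\Lambda(\lambda))$ by (3.2).

In the other cases, either $\mu\sim\lambda$, or (4.2) applies to $\Lambda(\xi_2)-\Lambda(\xi_3)$. Hence $\Phi_\sigma\in\mathcal S(\mu)$. If $\lambda\ge1$, then $|\Phi_\sigma|\gtrsim\mu\langle\mu\rangle^{-2}$ by (4.3). Six derivatives of $\Phi_\sigma^{-1}$ involve at most seven powers of $\Phi_\sigma^{-1}$, which gives the last claim. ∎

### 4.2. A trilinear estimate

**Proposition 4.4.** *Let $\hat f_j$ be supported in $\{\lambda_j/2\le|\xi|\le2\lambda_j\}$. Let $a_1,a_2,a_3\ge0$ and $z:=1-a_1-a_2-a_3\ge0$. Then*

$$
|\mathcal T_{1/\Phi_\sigma}(f_1,f_2,f_3)|\lesssim\frac{\langle\lambda\rangle^{16}}{\lambda_1\lambda_2\lambda_3}\,(\mu\lambda^{1/2})^{z}\prod_{j=1}^3\|f_j\|_{[a_j]}.\tag{4.5}
$$

*Proof.* Note that $\lambda_1\lambda_2\lambda_3\sim\mu\lambda^2$. By (4.1), Hölder's inequality, and Bernstein's inequality for $f_1$, a symbol in $\mathcal S(M)$ contributes

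$$
O\Big(M\mu^z\prod_j\|f_j\|_{[a_j]}\Big).\tag{4.6}
$$

So Lemma 4.3 proves (4.5) if $\lambda\ge1$ or if the case is elliptic. Assume from now on that $\lambda\le1$ and that the case is not elliptic. Write $\Phi=\Phi_\sigma$.

Fix a small constant $\theta_0$ with $\theta_0^2\in2^{\mathbb Z}$, and decompose

$$
\frac1\Phi=\frac{1-\chi(\Phi/(\mu\theta_0^2))}{\Phi}+\sum_{\theta\le\theta_0,\ \theta^2\in2^{\mathbb Z}}m_\theta,\qquad m_\theta=\frac{\varphi(\Phi/(\mu\theta^2))}{\Phi}.
$$

Since $\Phi\in\mathcal S(\mu)$, the first term belongs to $\mathcal S(\mu^{-1})$, and (4.6) suffices for it. By (4.4), on the support of $m_\theta$ we have

$$
\lambda\lesssim\theta,\qquad|\xi_1\wedge\xi_2|\lesssim\mu\lambda\theta .\tag{4.7}
$$

*Localization to sectors.* Take an even smooth partition of unity $\sum_e\chi_e=1$ on the unit circle, adapted to arcs of length $\theta$ around the directions $\pm e$. Put

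$$
m_{\theta,e}=m_\theta\,\chi_e(\xi_2/|\xi_2|)\prod_j\tilde\varphi(|\xi_j|/\lambda_j).
$$

Write $\xi=(\xi',\xi'')$, with $\xi'$ parallel and $\xi''$ orthogonal to $e$. By (4.7), and for $\theta_0$ small, all three frequencies satisfy

$$
|\xi_j'|\sim\lambda_j,\qquad|\xi_j''|\lesssim\lambda_j\theta\tag{4.8}
$$

on the support of $m_{\theta,e}$. We use the rescaled variables

$$
\frac{\xi_1'}{\mu},\qquad\frac{\xi_1''}{\mu\theta},\qquad\frac{\xi_2'}{\lambda},\qquad\frac{\xi_2''}{\lambda\theta}.\tag{4.9}
$$

*Smoothness on each sector.* Write $\Lambda(\xi)=q(0)|\xi'|+\Gamma(\xi)$, where

$$
\Gamma(\xi)=q(0)\frac{(\xi'')^2}{|\xi|+|\xi'|}+|\xi|\big(q(\xi)-q(0)\big).
$$

The second term is a symbol of order three near the origin. Hence, if $|\xi'|\sim r\lesssim\theta$ and $|\xi''|\lesssim r\theta$, then

$$
|\partial_{\xi'}^k\partial_{\xi''}^l\Gamma|\lesssim r\theta^2\,r^{-k}(r\theta)^{-l}.
$$

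It follows that $\sum_j\sigma_j\Gamma(\xi_j)$ and its derivatives in the variables (4.9) are $O(\mu\theta^2)$. This is immediate if $\mu\sim\lambda$. If $\mu\ll\lambda$, then $\sigma_2=-\sigma_3$, and it follows from

$$
\Gamma(\xi_3)-\Gamma(\xi_2)=\int_0^1\big(\xi_1'\partial_{\xi'}\Gamma+\xi_1''\partial_{\xi''}\Gamma\big)(\xi_2+s\xi_1)\,ds .
$$

Near a point of the support the signs of the $\xi_j'$ are constant. Since $\sum_j\xi_j'=0$, the function $\sum_j\sigma_j|\xi_j'|$ either vanishes identically there or equals $\pm2\xi_j'$ for one $j$. The second alternative would give $|\Phi|\gtrsim\mu$, which is impossible for small $\theta_0$.

Thus $\Phi=\sum_j\sigma_j\Gamma(\xi_j)$ near the support. In the variables (4.9), the function $\mu\theta^2m_{\theta,e}$ therefore has bounded support and bounded derivatives. So the inverse Fourier transform of $m_{\theta,e}$ has $L^1$ norm $O((\mu\theta^2)^{-1})$.

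*Summation over sectors.* Let $\Pi_{j,e}$ be a smooth Fourier cutoff, adapted to the set (4.8) and equal to $1$ there. These operators are uniformly bounded on $L^\infty$, and their symbols have bounded overlap as $e$ varies. Interpolation between $p=2$ and $p=\infty$ gives

$$
\big\|\,\|\Pi_{j,e}f\|_{L^p}\big\|_{\ell^p_e}\lesssim\|f\|_{L^p},\qquad2\le p\le\infty .\tag{4.10}
$$

The spectrum of $\Pi_{1,e}f_1$ lies in a rectangle of area $O(\mu^2\theta)$. Bernstein's inequality from $[a_1]$ to $[a_1+z]$ thus costs $(\mu\theta^{1/2})^z$, and

$$
|\mathcal T_{m_\theta}(f_1,f_2,f_3)|\lesssim\frac{(\mu\theta^{1/2})^z}{\mu\theta^2}\sum_e\prod_j\|\Pi_{j,e}f_j\|_{[a_j]}.
$$

The exponents $p_j=2/(1-a_j)$ are at least $2$ and satisfy $\sum_j1/p_j=1+z/2\ge1$. By Hölder's inequality in $e$ and (4.10), the sum is $O(\prod_j\|f_j\|_{[a_j]})$. Summing over $\theta\gtrsim\lambda$ proves (4.5). ∎

## 5. The Euler–Poisson system

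Throughout this section, $(n,v)\in C([0,T];\mathcal H^N)$ is a solution whose $\mathcal H^N$ norm stays below a small constant $\epsilon_*$.

### 5.1. Reformulation and nonlinear estimates

Put $g(s)=e^s-1-s$. The Poisson equation reads $\phi=Ln-Lg(\phi)$. The contraction principle gives a small solution $\phi\in H^{N+1}$, and it is the only solution in $H^2$ because the exponential is increasing. The kernel of $L$ is integrable, so

$$
\|\phi\|_{H^{N-1}}\lesssim\|n\|_{H^{N-1}},\qquad\|\phi\|_{k,[a]}\lesssim\|n\|_{k,[a]}\quad(k\le50,\ 0\le a\le1).\tag{5.1}
$$

Since $\operatorname{curl}v=0$, definition (1.3) is inverted by

$$
n=q^{-1}\operatorname{Re}u,\qquad v=\nabla|D|^{-1}\operatorname{Im}u .\tag{5.2}
$$

In particular $\|u\|_{H^N}\sim\|(n,v)\|_{\mathcal H^N}$. Using $v\cdot\nabla v=\frac12\nabla|v|^2$ and $q^2=\tau+L$, we rewrite (1.1) as

$$
(\partial_t+i\Lambda)u=|D|F,\tag{5.3}
$$

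where

$$
F=-q|D|^{-1}\operatorname{div}(nv)-i\Big(\tfrac12|v|^2+\tau\big(\ln(1+n)-n\big)-Lg(\phi)\Big).
$$

The quadratic part of $F$ is

$$
F_2=-q|D|^{-1}\operatorname{div}(nv)-\tfrac i2\Big(|v|^2-\tau n^2-L\big((Ln)^2\big)\Big).
$$

The remainder $F_3=F-F_2$ satisfies

$$
iF_3=\tau\big(\ln(1+n)-n+\tfrac12n^2\big)-L\big(g(\phi)-\tfrac12\phi^2\big)+\tfrac12L\big((\phi+Ln)\,Lg(\phi)\big).
$$

Leibniz's rule, Hölder's inequality, (5.1) and the boundedness of the Riesz transforms give

$$
\|F\|_{50,[2a-1]}\lesssim\|(n,v)\|_{50,[a]}^2\qquad(0<a<1),\tag{5.4}
$$

$$
\|F_3\|_{50,[-b]}\lesssim\|n\|^2_{50,[\frac12+\frac\delta2]}\,\|n\|_{H^{50}}.\tag{5.5}
$$

### 5.2. Energy estimates

We use a cubic correction of the energy, in the spirit of [11]. Put

$$
\mathcal P(t)=\|(n,v)(t)\|_{20,[\frac12+\frac\delta2]}.
$$

**Proposition 5.1.** *For $t\in[0,T]$,*

$$
\|u(t)\|_{H^N}^2\lesssim\|u(0)\|_{H^N}^2+\|u(t)\|_{L^2}^2+\int_0^t\mathcal P(s)^2\|u(s)\|_{H^N}^2\,ds .\tag{5.6}
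$$

*Proof.* Let $\rho=\ln(1+n)$ and $G=g(\rho)-g(\phi)$. Then $\phi=L\rho+LG$, and

$$
\partial_t\rho+\operatorname{div}v=-v\cdot\nabla\rho,\qquad
\partial_tv+\nabla q^2\rho=-v\cdot\nabla v-\nabla LG .\tag{5.7}
$$

Set $U=q\rho-i|D|^{-1}\operatorname{div}v$. By Moser's estimates and smallness, $U$ and $u$ have comparable norms, both in $L^2$ and in $H^N$. We have

$$
(\partial_t+i\Lambda)U=\mathcal N:=-q(v\cdot\nabla\rho)+i|D|^{-1}\operatorname{div}(v\cdot\nabla v)-i|D|LG .
$$

With $G_2=\frac12(\rho^2-(L\rho)^2)$, Moser's estimates also give

$$
\|G\|_{H^{N-1}}\lesssim\mathcal P\|U\|_{H^N},\qquad\|G-G_2\|_{H^{N-1}}\lesssim\mathcal P^2\|U\|_{H^N}.\tag{5.8}
$$

The Lebesgue exponent $p$ in $\mathcal P$ satisfies $2<p<\infty$. Bernstein's inequality and the algebra property of $W^{k,p}$ for $k\ge1$ therefore give

$$
\sum_\mu\langle\mu\rangle^{17}\|U_\mu\|_{L^\infty}\lesssim\mathcal P,\qquad\sum_\mu\langle\mu\rangle^{16}\|\mathcal N_\mu\|_{L^\infty}\lesssim\mathcal P^2 .\tag{5.9}
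$$

*The transport structure.* We claim that

$$
\mathcal N_\lambda=-v\cdot\nabla U_\lambda+R^{(\lambda)},\qquad\sum_{\lambda\gtrsim1}\lambda^{2N}\|R^{(\lambda)}\|_{L^2}^2\lesssim\mathcal P^2\|U\|_{H^N}^2 .\tag{5.10}
$$

Indeed,

$$
R^{(\lambda)}=-[qP_\lambda,v\cdot\nabla]\rho+i\big[|D|^{-1}\operatorname{div}P_\lambda,\,v\cdot\nabla\big]v-i|D|LP_\lambda G .
$$

The last term is covered by (5.8). In the commutators, split $v$ at frequency $\lambda/32$. For the low part, use the first moment of the kernel of the multiplier. For the high part $v_{\rm hi}$, estimate the two terms separately. This gives

$$
\|[qP_\lambda,v\cdot\nabla]\rho\|_{L^2}\lesssim q(\lambda)\Big(\|\nabla v\|_{L^\infty}\sum_{\lambda'\sim\lambda}\|\rho_{\lambda'}\|_{L^2}+\|\nabla\rho\|_{L^\infty}\|v_{\rm hi}\|_{L^2}\Big).
$$

The other commutator obeys the same bound with $q(\lambda)$ replaced by $1$ and $\rho$ by $v$. Square summation proves (5.10).

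*The cubic terms.* Let $W$ be a real radial symbol, compactly supported in $\{|\xi|\ge2\}$, with $|\partial^\alpha W|\lesssim|\xi|^{N-|\alpha|}$. The constants below depend only on these bounds. For $E=\frac12\|W(D)U\|_{L^2}^2$, (5.7) and (5.8) give

$$
\frac{dE}{dt}=I_1+I_2+I_3+O\big(\mathcal P^2\|U\|_{H^N}^2\big),
$$

where

$$
I_1=-\int(v\cdot\nabla\rho)\,W^2q^2\rho,\qquad
I_2=-\int(v\cdot\nabla v)\cdot W^2v,\qquad
I_3=\int G_2\,LW^2\operatorname{div}v .
$$

Insert $\rho=(2q)^{-1}(U+\bar U)$ and $v=(2i)^{-1}\nabla|D|^{-1}(U-\bar U)$. Then

$$
I_1+I_2+I_3=\sum_\sigma\mathcal T_{m_\sigma}(U^{\sigma_1},U^{\sigma_2},U^{\sigma_3}),
$$

where we symmetrize the symbols under simultaneous permutations of the pairs $(\xi_j,\sigma_j)$. Decompose the three factors dyadically, and relabel so that $\lambda_1=\mu$. Only regions with $\lambda\ge1$ contribute. We claim that

$$
m_\sigma\in\mathcal S(\langle\mu\rangle^3\lambda^{2N})\ \text{ in the elliptic case},\qquad
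m_\sigma\in\mathcal S(\mu\langle\mu\rangle^2\lambda^{2N})\ \text{ otherwise}.\tag{5.11}
$$

If $\mu\sim\lambda$, all the symbols lie in $\mathcal S(\lambda^{2N+1})$ by (3.2), which suffices. If $\mu\ll\lambda$, there are four possibilities for the low frequency factor.

1. It is the factor carrying $W^2$. Then $\mu\gtrsim1$, and the symbol lies in $\mathcal S(\mu^{2N}\lambda^2)\subset\mathcal S(\mu^2\lambda^{2N})$.

2. It is the factor $\nabla\rho$ of $I_1$, or the factor $\nabla v$ of $I_2$. The symbol lies in $\mathcal S(\mu\langle\mu\rangle\lambda^{2N})$.

3. It is the transporting velocity in $I_1$ or $I_2$. After symmetrization in the two high frequencies, their contribution is a constant multiple of
$$
\frac{\xi_2(Wq)^2(\xi_3)+\xi_3(Wq)^2(\xi_2)}{q(\xi_2)q(\xi_3)}
\qquad\text{or}\qquad
\frac{\xi_2\cdot\xi_3}{|\xi_2||\xi_3|}\big(\xi_2W^2(\xi_3)+\xi_3W^2(\xi_2)\big).
$$
Both vanish for $\xi_3=-\xi_2$. By (4.2), the symbol lies in $\mathcal S(\mu\lambda^{2N})$.

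4. It is one of the two factors of $G_2$. The symbol is a constant multiple of $q(\xi_1)^{-1}(k_0-L(\xi_1)k_1)$, where
$$
k_l=\sigma_3\frac{L(\xi_2)^l}{q(\xi_2)}|\xi_3|(LW^2)(\xi_3)+\sigma_2\frac{L(\xi_3)^l}{q(\xi_3)}|\xi_2|(LW^2)(\xi_2).
$$
It lies in $\mathcal S(\langle\mu\rangle\lambda^{2N})$. If $\sigma_2=-\sigma_3$, then $k_l$ vanishes for $\xi_3=-\xi_2$, and (4.2) gives an extra factor $\mu/\lambda$.

This proves (5.11).

*The correction.* By Lemma 4.3 and (5.11),

$$
e_\sigma:=\frac{m_\sigma}{i\Phi_\sigma}\in\mathcal S(\langle\mu\rangle^{16}\lambda^{2N})
$$

in all cases. Define

$$
E_3=\sum_\sigma\sum_{\lambda_1,\lambda_2,\lambda_3}\mathcal T_{e_\sigma}\big(U_{\lambda_1}^{\sigma_1},U_{\lambda_2}^{\sigma_2},U_{\lambda_3}^{\sigma_3}\big).
$$

By (4.1) and (5.9), $|E_3|\lesssim\mathcal P\|U\|_{H^N}^2$.

When we differentiate $E_3$, the linear part of the equation multiplies $e_\sigma$ by $-i\Phi_\sigma$. This cancels $I_1+I_2+I_3$. In the remaining terms, one factor $U$ is replaced by $\mathcal N$.

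If it is the lowest frequency factor, (4.1) and (5.9) bound the total by $O(\mathcal P^2\|U\|_{H^N}^2)$. For the other two factors we use (5.10). The terms containing $R^{(\lambda)}$ obey the same bound, by the Cauchy–Schwarz inequality in $\lambda$.

The two transport terms must be kept together. Put $f_j=U_{\lambda_j}^{\sigma_j}$ and use the kernel (4.1). For fixed $y_1,y_2$, integration by parts gives

$$
\begin{aligned}
&\int f_1(x-y_1)\Big[(v\cdot\nabla f_2)(x-y_2)\,f_3(x)+f_2(x-y_2)\,(v\cdot\nabla f_3)(x)\Big]dx\\
&\quad=\int f_1(x-y_1)\big(v(x-y_2)-v(x)\big)\cdot\nabla f_2(x-y_2)\,f_3(x)\,dx\\
&\qquad-\int\operatorname{div}\big(f_1(x-y_1)v(x)\big)f_2(x-y_2)\,f_3(x)\,dx .
\end{aligned}
$$

The right side is bounded by a constant times

$$
(1+\lambda|y_2|)\langle\mu\rangle\,\|v\|_{W^{1,\infty}}\|f_1\|_{L^\infty}\|f_2\|_{L^2}\|f_3\|_{L^2}.
$$

We integrate against $|K|$ and sum using (5.9). Altogether,

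$$
\Big|\frac d{dt}(E+E_3)\Big|\lesssim\mathcal P^2\|U\|_{H^N}^2 .
$$

Integrate in time, take $W=|\xi|^N(1-\chi(|\xi|/2))\chi(|\xi|/R)$, and let $R\to\infty$. The terms $E_3$ are absorbed because $\mathcal P\lesssim\epsilon_*$. This gives (5.6). ∎

### 5.3. The normal form

Define

$$
X(T)=\sup_{0\le t\le T}\Big(\|u(t)\|_{H^N}+\sup_{\lambda\le1}\lambda^{\gamma-1}\|u_\lambda(t)\|_{L^2}+\max_{a\in\mathcal A}\langle t\rangle^{d(a)}\|u(t)\|_{[a]}\Big).
$$

In Sections 5.3 and 5.4 we assume $X(T)\le\epsilon_1$, with $\epsilon_1$ small. We first record four consequences. The definition gives at once

$$
\|u_\lambda\|_{L^2}\lesssim\epsilon_1\lambda^{1-\gamma}\langle\lambda\rangle^{-50}\qquad\text{for all }\lambda .\tag{5.12}
$$

Next, for $\lambda\ge1$ and $a\in\mathcal A$,

$$
\|u_\lambda\|_{[a]}\lesssim\epsilon_1\min\big(\langle t\rangle^{-d(a)},\lambda^{1-N}\big)\le\epsilon_1\langle t\rangle^{-d(a)+\kappa}\lambda^{-\kappa(N-1)} .
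$$

Since $\kappa(N-1)\ge59$, this and (5.2) imply

$$
\|u\|_{50,[a]}+\|(n,v)\|_{50,[a]}\lesssim\epsilon_1\langle t\rangle^{-d(a)+\kappa}.\tag{5.13}
$$

By (5.4), for the three middle indices of $\mathcal A$,

$$
\begin{aligned}
\|F\|_{50,[-2\delta]}&\lesssim\epsilon_1^2\langle t\rangle^{-1+2\delta+2\kappa},\\
\|F\|_{50,[0]}&\lesssim\epsilon_1^2\langle t\rangle^{-1+\delta/3+2\kappa},\\
\|F\|_{50,[\delta]}&\lesssim\epsilon_1^2\langle t\rangle^{-1-\delta/3+2\kappa}.
\end{aligned}\tag{5.14}
$$

Finally, for all $\nu$,

$$
\|u_\nu\|_{[\delta]}\lesssim\epsilon_1\nu^{1+3\delta/4}\langle t\rangle^{-\delta^2/8}.\tag{5.15}
$$

To see this, interpolate between $a=0$ and $a=\frac12-\delta$ to get $\|u_\nu\|_{[\delta]}\lesssim\epsilon_1\langle t\rangle^{-\delta}$. This suffices for $\nu\ge1$. For $\nu\le1$, Bernstein's inequality also gives $\|u_\nu\|_{[\delta]}\lesssim\epsilon_1\nu^{1+\delta-\gamma}$. Take the geometric mean with weights $\delta/8$ and $1-\delta/8$, and note that $(1+\delta-\gamma)(1-\delta/8)\ge1+3\delta/4$.

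We now define the normal form. By (5.2), $F_2$ is a finite sum of terms

$$
m_3(D)\big(m_1(D)u^{\sigma_1}\cdot m_2(D)u^{\sigma_2}\big),
$$

where $|\partial^\alpha m_j|\lesssim\langle\xi\rangle|\xi|^{-|\alpha|}$ for $j=1,2$, and $|\partial^\alpha m_3|\lesssim|\xi|^{-|\alpha|}$. To each term we associate the bilinear Fourier multiplier $B$ with symbol

$$
\frac{i\,|\xi_1+\xi_2|\,m_3(\xi_1+\xi_2)\,m_1(\xi_1)\,m_2(\xi_2)}{\Lambda(\xi_1+\xi_2)-\sigma_1\Lambda(\xi_1)-\sigma_2\Lambda(\xi_2)} .
$$

Summing over these terms, put

$$
\mathcal B=\sum B(u^{\sigma_1},u^{\sigma_2}),\qquad w=u+\mathcal B .
$$

Then (5.3) gives

$$
(\partial_t+i\Lambda)w=\mathcal C:=|D|F_3+\sum\Big(B\big(|D|F^{\sigma_1},u^{\sigma_2}\big)+B\big(u^{\sigma_1},|D|F^{\sigma_2}\big)\Big).\tag{5.16}
$$

Here $B$ is understood as the sum over the dyadic pieces of its two arguments. The computation leading to (5.16) is valid for each pair of pieces. The estimates below show that the sums converge absolutely at each output frequency.

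Let $\lambda_1,\lambda_2$ be the input frequencies, in either order, and $\lambda_3$ the output frequency. As before, $\mu$ and $\lambda$ are the smallest and the largest of the three. Put $\nu=\min(\lambda_1,\lambda_2)$. For nonzero terms,

$$
\lambda\sim\max(\lambda_1,\lambda_2),\qquad\mu\sim\nu\lambda_3/\lambda .
$$

By Proposition 4.4 and duality, if $a_j\ge0$ and $z=1-a_1-a_2-a_3\ge0$, then

$$
\|P_{\lambda_3}B(f_{\lambda_1},h_{\lambda_2})\|_{[-a_3]}\lesssim\frac{\langle\lambda\rangle^{18}}{\lambda_1\lambda_2}(\mu\lambda^{1/2})^z\,\|f_{\lambda_1}\|_{[a_1]}\|h_{\lambda_2}\|_{[a_2]}.\tag{5.17}
$$

This bound is symmetric in the two inputs and independent of the signs, which we now omit.

**Proposition 5.2.** *On $[0,T]$, for all $\lambda_3$ and all $a\in\mathcal A$,*

$$
\|\mathcal C_{\lambda_3}\|_{[-b]}\lesssim\epsilon_1^3\langle\lambda_3\rangle^{-20}\langle t\rangle^{-1-\delta/8},\tag{5.18}
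$$

$$
\|\mathcal B_{\lambda_3}\|_{[-b]}\lesssim\epsilon_1^2\langle\lambda_3\rangle^{-20},\qquad\|\mathcal B_{\lambda_3}\|_{L^2}\lesssim\epsilon_1^2\lambda_3,\tag{5.19}
$$

$$
\|\mathcal B\|_{[a]}\lesssim\epsilon_1^2\langle t\rangle^{-d(a)-\delta^2/40}.\tag{5.20}
$$

*Proof of (5.18).* The term $|D|F_3$ is covered by (5.5) and (5.13). For the other terms, apply (5.17) once with $(a_1,a_2,a_3)=(\delta,0,b)$ and once with $(0,0,b)$. By (5.12), (5.14) and $\mu\le\nu\le\lambda_2$,

$$
\|P_{\lambda_3}B(|D|F_{\lambda_1},u_{\lambda_2})\|_{[-b]}\lesssim\epsilon_1^3\langle\lambda\rangle^{-31}\nu^{-\gamma}\langle t\rangle^{-1+2\kappa}\min\big\{\langle t\rangle^{-\delta/3},\ \nu^\delta\langle t\rangle^{\delta/3}\big\}.
$$

The minimum is at most the geometric mean with weights $3/4$ and $1/4$, which is $\nu^{\delta/4}\langle t\rangle^{-\delta/6}$. Since $\gamma<\delta/4$,

$$
\sum_{\lambda_1,\lambda_2}\nu^{\delta/4-\gamma}\langle\lambda\rangle^{-31}\lesssim\langle\lambda_3\rangle^{-20}.
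$$

As $2\kappa\le\delta/24$, this proves (5.18).

*Proof of (5.19).* Apply (5.17) with $(0,0,b)$, and use (5.12):

$$
\|\mathcal B_{\lambda_3}\|_{[-b]}\lesssim\epsilon_1^2\sum_{\lambda_1,\lambda_2}\nu^{\delta-2\gamma}\langle\lambda\rangle^{-31}\lesssim\epsilon_1^2\langle\lambda_3\rangle^{-20}.
$$

With $(0,0,0)$ we have $z=1$. Using $\mu\sim\nu\lambda_3/\lambda$, we get

$$
\|\mathcal B_{\lambda_3}\|_{L^2}\lesssim\epsilon_1^2\lambda_3\sum_{\nu\le\lambda}\nu^{1-\gamma}\lambda^{-1/2-\gamma}\langle\lambda\rangle^{-32}\lesssim\epsilon_1^2\lambda_3 .
$$

*Proof of (5.20).* We may assume $\lambda_2=\nu$. Use Bernstein's inequality from $L^2$ to $[a]$, and then (5.17) with $(a,\delta,0)$. Here $z=1-a-\delta\ge\delta$. By (5.13), (5.15) and $\mu\le\lambda_3$,

$$
\|P_{\lambda_3}B(u_{\lambda_1},u_\nu)\|_{[a]}\lesssim\epsilon_1^2\,\lambda_3^{1-\delta}\,\nu^{3\delta/4}\,\lambda^{z/2-1}\langle\lambda\rangle^{-32}\langle t\rangle^{-d(a)+\kappa-\delta^2/8}.
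$$

Summing over $\lambda_3\le\lambda$ and $\nu\le\lambda$ leaves $\lambda^{z/2-\delta/4}\langle\lambda\rangle^{-32}$, which is summable in $\lambda$. Finally, $\kappa-\delta^2/8=-\delta^2/40$. ∎

### 5.4. Decay and the refined Strichartz estimate for (1.1)

**Proposition 5.3.** *Assume (1.4) and $X(T)\le\epsilon_1$. Then, on $[0,T]$,*

$$
\|u(t)\|_{[a]}\lesssim(\epsilon+\epsilon_1^2)\langle t\rangle^{-d(a)}\qquad(a\in\mathcal A),\tag{5.21}
$$

$$
\|u_\lambda(t)\|_{L^2}\lesssim(\epsilon+\epsilon_1^2)\lambda^{1-\gamma}\qquad(\lambda\le1).\tag{5.22}
$$

*Proof.* By (1.4), $\|u_\lambda(0)\|_{L^1}\lesssim\epsilon$ for all $\lambda$. Bernstein's inequality, and interpolation with the $H^N$ bound, give

$$
\|u_\lambda(0)\|_{L^2}\lesssim\epsilon\lambda,\qquad\|u_\lambda(0)\|_{[-b]}\lesssim\epsilon\langle\lambda\rangle^{-N\delta}\le\epsilon\langle\lambda\rangle^{-20}.\tag{5.23}
$$

Apply (3.3) to Duhamel's formula for (5.16). By (5.18), (5.19) and (5.23),

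$$
\|w_\lambda(t)\|_{[a]}\lesssim(\epsilon+\epsilon_1^2)\lambda^{b-a}\langle\lambda\rangle^{-16}\Big(\langle t\rangle^{-d(a)}+\int_0^t\langle t-s\rangle^{-d(a)}\langle s\rangle^{-1-\delta/8}\,ds\Big).
$$

The integral is $O(\langle t\rangle^{-d(a)})$ because $d(a)<1$. The sum over $\lambda$ converges because $\delta\le b-a\le1$. Since $u=w-\mathcal B$, (5.20) now gives (5.21).

For (5.22), apply Corollary 3.3 to (5.3) and (5.16). Its hypotheses hold with $K\lesssim\epsilon+\epsilon_1^2$, by (5.23), (5.19), the first line of (5.14), and (5.18). ∎

### 5.5. Proof of Theorem 1.2

We use the classical local theory [15, 16] in the following form. It applies because (5.7) is a symmetric hyperbolic system when $\tau>0$, and a pair of transport equations when $\tau=0$, with source terms that lose no derivatives.

**Proposition 5.4.** *There are $\epsilon_*>0$ and $T_0>0$ such that all data with $\|(n_0,v_0)\|_{\mathcal H^N}\le\epsilon_*$ generate a unique solution of (1.1) in*

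$$
C([0,T_0];\mathcal H^N)\cap C^1([0,T_0];\mathcal H^{N-1}).
$$

In particular, a solution can be continued as long as its $\mathcal H^N$ norm stays below $\epsilon_*$. Let $[0,T^*)$ be the maximal interval of existence for the data in (1.4).

**Lemma 5.5.** *If $\epsilon_0$ is small enough, then $T^*=\infty$ and $X(T)\lesssim\epsilon$ for all $T$.*

*Proof.* By (5.23) and Sobolev embedding, $X(0)\lesssim\epsilon$. The function $X$ is finite and continuous on $[0,T^*)$. For its middle term, this follows from (5.3), which gives

$$
\big|\,\|u_\lambda(t)\|_{L^2}-\|u_\lambda(t')\|_{L^2}\big|\lesssim\lambda\int_{t'}^t\|F\|_{L^2}\,ds,\qquad t'\le t .
$$

Suppose that $X(T)\le\epsilon_1$, with $\epsilon_1$ small. Proposition 5.3 bounds the last two terms of $X(T)$ by $O(\epsilon+\epsilon_1^2)$. This includes the $L^2$ norm, which corresponds to $a=0$. By (5.13),

$$
\int_0^T\mathcal P^2\,dt\lesssim\epsilon_1^2\int_0^\infty\langle t\rangle^{-1-\delta/3+2\kappa}\,dt\lesssim\epsilon_1^2 .
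$$

Proposition 5.1 then gives $\|u(t)\|_{H^N}\lesssim\epsilon+\epsilon_1^2$. Hence

$$
X(T)\le C(\epsilon+\epsilon_1^2),
$$

with $C$ independent of $T$. We may also assume $X(0)\le C\epsilon$.

Take $\epsilon_1=4C\epsilon$, and take $\epsilon_0$ so small that $\epsilon_1^2\le\epsilon$ and $\epsilon_1$ is a small multiple of $\epsilon_*$. Then $X(T)\le\epsilon_1$ implies $X(T)\le\epsilon_1/2$. By continuity, $X(T)\le2C\epsilon$ for all $T<T^*$. Proposition 5.4 gives $T^*=\infty$. ∎

*Conclusion.* Lemma 5.5 gives the solution for $t\ge0$ and the first bound in (1.5). Uniqueness follows from Proposition 5.4. By Sobolev embedding, (5.1), and (5.13) with $a=1-2\delta$,

$$
\|(n,v,\phi)(t)\|_{L^\infty}\lesssim\epsilon\langle t\rangle^{-\beta+2\delta+\kappa},
$$

which gives the second bound in (1.5).

By (5.18) and Bernstein's inequality,

$$
\|\mathcal C(t)\|_{L^2}\lesssim\sum_\lambda\lambda^b\|\mathcal C_\lambda(t)\|_{[-b]}\lesssim\epsilon^3\langle t\rangle^{-1-\delta/8}.
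$$

So $e^{it\Lambda}w(t)$ converges in $L^2$ to some $u_+$. By (5.20) with $a=0$, $\|w(t)-u(t)\|_{L^2}\to0$. Thus $e^{it\Lambda}u(t)\to u_+$ in $L^2$. The uniform $H^N$ bound shows that $u_+\in H^N$ and that the convergence holds in $H^s$ for all $s<N$.

Negative times follow from the symmetry $(n,v)(t)\mapsto(n,-v)(-t)$. This proves Theorem 1.2. ∎

## References

[1] J. Bae and D. Kawagoe, *Nonexistence of multi-dimensional solitary waves for the Euler–Poisson system*, Phys. D (2024).

[2] J. Bae and B. Kwon, *Small amplitude limit of solitary waves for the Euler–Poisson system*, J. Differential Equations 266 (2019).

[3] H. Cui, preprint on long time smooth solutions of the two-dimensional Euler–Poisson system for ions, 2025. (Cited from memory; not used in the proofs.)

[4] Y. Deng, A. D. Ionescu, B. Pausader and F. Pusateri, *Global solutions of the gravity-capillary water-wave system in three dimensions*, Acta Math. 219 (2017).

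[5] L. Grafakos and X. Li, *The disc as a bilinear multiplier*, Amer. J. Math. 128 (2006).

[6] Y. Guo, *Smooth irrotational flows in the large to the Euler–Poisson system in $\mathbb R^{3+1}$*, Comm. Math. Phys. 195 (1998).

[7] Y. Guo, L. Han and J. Zhang, *Absence of shocks for one dimensional Euler–Poisson system*, Arch. Ration. Mech. Anal. 223 (2017).

[8] Y. Guo, A. D. Ionescu and B. Pausader, *Global solutions of the Euler–Maxwell two-fluid system in 3D*, Ann. of Math. 183 (2016).

[9] Y. Guo and B. Pausader, *Global smooth ion dynamics in the Euler–Poisson system*, Comm. Math. Phys. 303 (2011).

[10] S. Gustafson, K. Nakanishi and T.-P. Tsai, *Scattering theory for the Gross–Pitaevskii equation in three dimensions*, Commun. Contemp. Math. 11 (2009).

[11] J. K. Hunter, M. Ifrim, D. Tataru and T. K. Wong, *Long time solutions for a Burgers–Hilbert equation via a modified energy method*, Proc. Amer. Math. Soc. 143 (2015).

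[12] M. Ifrim, B. Pineau and D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

[13] A. D. Ionescu and B. Pausader, *The Euler–Poisson system in 2D: global stability of the constant equilibrium solution*, Int. Math. Res. Not. (2013).

[14] M. Kamet and A. Tesfahun, *Enhanced lifespan of solutions to Whitham–Boussinesq system with surface tension*, arXiv:2609.23612.

[15] T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Ration. Mech. Anal. 58 (1975).

[16] D. Lannes, F. Linares and J.-C. Saut, *The Cauchy problem for the Euler–Poisson system and derivation of the Zakharov–Kuznetsov equation*, in Studies in Phase Space Analysis with Applications to PDEs, Birkhäuser, 2013.

[17] D. Li and Y. Wu, *The Cauchy problem for the two dimensional Euler–Poisson system*, J. Eur. Math. Soc. 16 (2014).

[18] D. Pilod, S. Selberg, N. S. Taki and A. Tesfahun, *Improved existence time for the Whitham equation and a Whitham–Boussinesq system*, arXiv preprint, August 2025.

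[19] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[20] T. C. Sideris, *Formation of singularities in three-dimensional compressible fluids*, Comm. Math. Phys. 101 (1985); M. A. Rammaha, *Formation of singularities in compressible fluids in two-space dimensions*, Proc. Amer. Math. Soc. 107 (1989).

[21] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[22] W. A. Strauss, *Nonlinear scattering theory at low energy*, J. Funct. Anal. 41 (1981).

[23] A. Tesfahun and S. Selberg, *Improved existence time for a capillary-gravity Boussinesq system*, arXiv:2609.39891.

[24] X. Wang, *Global solution for the 3D gravity water waves system above a flat bottom*, Adv. Math. 346 (2019).

[25] F. Zheng, *Long-term regularity of 3D gravity water waves*, Comm. Pure Appl. Math. 75 (2022); arXiv:1910.01912.
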